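# Global stability of three-dimensional shear flows and rotating convection beyond the energy threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** A laminar flow is globally stable if perturbations of every size decay. For three-dimensional perturbations of arbitrary wavelength, the best known sufficient conditions for the classical flows come from the energy method and date from the 1960s. This paper goes beyond them in two settings. First, plane Couette flow, plane Poiseuille flow and pipe flow are shown to be globally exponentially stable on an interval of Reynolds numbers that extends strictly above the energy threshold. This interval, which we do not evaluate numerically, is the same for all periods and for the unbounded channel or pipe. Second, a rotating layer heated from below, with no-slip walls, is shown to be globally stable when $\mathrm{Ra}\le\min\{(\mathrm{Ta}/9)^{2/3},(\mathrm{Pr}^2\mathrm{Ta}/4)^{2/5}\}$, whereas the energy threshold is about $1708$ at every rotation rate. Both proofs rely on a spectral reduction: the energy is corrected by a quadratic form in selected modes, and the remaining modes are absorbed by the dissipation.

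**Keywords:** Navier–Stokes equations, global stability, energy method, modal decomposition, LMI

## 1. Introduction

A basic question of hydrodynamic stability is to find the parameters for which a laminar flow attracts every other motion. Linearization does not answer it. Plane Couette flow, for instance, is linearly stable at all Reynolds numbers [19], and yet it becomes turbulent.

The standard tool is the energy method [17,20], which finds the largest parameter for which the energy of every perturbation decreases monotonically. In the usual units, this *energy threshold* is $\mathrm{Re}_E\approx20.66$ for plane Couette flow [11], $49.6$ for plane Poiseuille flow [1,12] and $81.49$ for pipe flow [12]. For convection between no-slip plates it is $\mathrm{Ra}_E\approx1708$ [11]. Since the Coriolis force does no work, this value ignores rotation, although the linear threshold grows like $\mathrm{Ta}^{2/3}$ [2].

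To the best of our knowledge, none of these thresholds has been exceeded for three-dimensional perturbations of arbitrary size and wavelength (at finite Prandtl number, in the case of convection). The difficulty is that the nonlinearity conserves the energy, but produces cubic terms in the derivative of other quadratic functionals.

Two approaches have been developed in response. The first uses generalized energies, see [13] for plane Couette flow and [7,15,22] for rotating convection. It reaches higher thresholds, but only for small initial data. The second, due to Goulart and Chernyshenko [8], searches numerically for polynomial Lyapunov functionals of finitely many modes and of the energy of the tail. It has been applied to a rotating Couette flow under a symmetry restriction [10], and to two-dimensional plane Couette flow at prescribed periods [5]. Its conclusions depend on the periodic cell, and the number of modes grows with the size of the cell. Let us also mention the bounds on heat transport in rotating convection at infinite or large Prandtl number [3,23].

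In this paper we adapt the spectral reduction used by Lhachemi and Prieur [14] for reaction-diffusion equations coupled with an ODE. There, finitely many modes enter the Lyapunov functional through a matrix that solves a linear matrix inequality (LMI), and the residual of the truncation is bounded by the dissipation of the neglected modes. We use modal coefficients that depend on the position along the walls, so that the reduction does not depend on the cell.

For shear flows, the main new ingredient is a pointwise estimate of the local energy by the residual. It confines the cubic terms to regions where they are small, and shows that the energy threshold is not sharp (Theorem 1 and Corollary 1). For rotating convection, a single cross term gives an explicit threshold that tends to infinity with the rotation rate (Theorem 2 and Corollary 2). Compared with [7,13,15], the data are not assumed to be small. Compared with [5,10], the perturbations are fully three-dimensional and the thresholds hold in all cells. Unlike those two papers, however, Theorem 1 gives no numerical value.

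Several other ingredients are borrowed. Lemma 2 combines the compensating forms of Shizuta and Kawashima [21] with the separation argument behind the Kalman–Yakubovich–Popov lemma [18]. Lemma 3 localizes Hopf's boundary-layer construction [9], which underlies the background method [4]. A coupling of vertical vorticity and temperature already appears in [7], and the maximum principle is used for rotating convection in [23].

Section 2 fixes the notation. Shear flows are treated in Section 3 and rotating convection in Section 4. Section 5 lists what remains open.

## 2. Notation and properties

We consider two geometries. In the *channel*, $d=2$ and $\Sigma=(0,1)$. In the *pipe*, $d=1$ and $\Sigma$ is the unit disc. Points are written $(x,y)\in\mathbb R^d\times\Sigma$, and $e_1$ is the first $x$-direction. A *cell* $\Gamma$ is a product of $d$ factors, each equal to $\mathbb R$ or to a circle of arbitrary length, and $\Omega=\Gamma\times\Sigma$. Functions that decay in $x\in\mathbb R^d$ are identified with their periodizations on $\Gamma$. Constants denoted by $C$ never depend on $\Gamma$.

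The norm and inner product of $L^2$, over $\Omega$ or $\Sigma$, are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$. Let $\mathcal V$ be the space of divergence-free fields in $H^1_0(\Omega)^3$. For $k\in\mathbb R^d$, set $\nabla_k=(ik,\nabla_y)$, and define $\Delta_k$ and $\operatorname{curl}_k$ accordingly. Let $\mathcal H_k$ be the orthogonal complement of $\nabla_kH^1(\Sigma)$ in $L^2(\Sigma;\mathbb C^3)$, with projector $\mathbb P_k$, and let $\mathcal V_k=\mathcal H_k\cap H_0^1$. The Fourier transform in $x$ of $u\in\mathcal V$ satisfies $\hat u(k)\in\mathcal V_k$. In the pipe, $\mathbb A$ denotes the average of a vector field over the rotations about the axis. In the channel, $\mathbb A$ is the identity.

Let $\rho_1$ be the convolution of $(1+|x|)^{-d-1}$ with a nonnegative Schwartz function whose Fourier transform is supported in the unit ball, normalized so that $\int\rho_1=1$. Then $\rho_1$ is comparable to $(1+|x|)^{-d-1}$. For $\epsilon\in(0,1]$, the weight $\rho(x)=\epsilon^d\rho_1(\epsilon x)$ satisfies

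$$|\partial^\alpha\rho|\le C_\alpha\epsilon^{|\alpha|}\rho,\qquad \rho(x+z)\le C(1+|z|)^{d+1}\rho(x),\qquad \hat\rho(k)=0\ \text{ for }|k|\ge\epsilon. \tag{1}$$

We write $\rho_x=\rho(\cdot-x)$ and define the local norm $[f]_x=(\int_\Omega\rho_x|f|^2)^{1/2}$. By Fubini's theorem, Poincaré's inequality on $\Sigma$, and (1),

$$\int_\Gamma[f]_x^2\,dx=\|f\|^2,\qquad [f]_x\le C[\nabla f]_x\ \ (f\in H^1_0),\qquad [K*f]_x\le C_K[f]_x \tag{2}$$

for every Schwartz kernel $K(x)$. The constants in (1) and (2) do not depend on $\epsilon$.

A *solution* is a Leray–Hopf weak solution. It is weakly continuous in $L^2$, locally square integrable in time with values in $H_0^1$, and satisfies the energy inequality on $[s,t]$ for all $t\ge s$, for $s=0$ and almost every $s>0$. We call such times $s$ *regular*.

## 3. Parallel shear flows

### 3.1 Perturbation system

Let $U\in C^\infty(\overline\Sigma)$ be nonconstant, and radial in the pipe. Perturbations of the laminar flow $U(y)e_1$ with viscosity $\nu$ satisfy

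$$u_t+U\partial_1u+(u\cdot\nabla U)e_1+u\cdot\nabla u+\nabla p=\nu\Delta u,\qquad \operatorname{div}u=0,\qquad u|_{\partial\Omega}=0. \tag{3}$$

The energy inequality reads

$$\|u(t)\|^2+2\int_s^t\big(\nu\|\nabla u\|^2+\langle u\cdot\nabla U,u_1\rangle\big)\le\|u(s)\|^2. \tag{4}$$

Let $\nu_E\in(0,\infty)$ be the least number such that

$$\mathcal D_k(v)=\nu_E\|\nabla_kv\|^2+\operatorname{Re}\langle v\cdot\nabla U,v_1\rangle\ge0\qquad\text{for all }k\in\mathbb R^d,\ v\in\mathcal V_k.$$

The energy threshold is $1/\nu_E$. By Parseval's identity, $\mathcal D(u)=\nu_E\|\nabla u\|^2+\langle u\cdot\nabla U,u_1\rangle$ is nonnegative on $\mathcal V$ in every cell. Moreover,

$$\|\nabla u\|^2\le C\big(\mathcal D(u)+\|u\|^2\big). \tag{5}$$

Set $\mathcal L_kv=\nu_E\Delta_kv-ik_1Uv-(v\cdot\nabla U)e_1$. A *neutral mode* is a smooth nonzero $v\in\mathcal V_k$ such that $\mathbb P_k\mathcal L_kv=isv$, for some $k\in\mathbb R^d$ and $s\in\mathbb R$. Our goal is to prove global stability for some $\nu<\nu_E$ when there is no neutral mode.

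### 3.2 Preliminary spectral reduction

We begin with the modes that $\mathcal D$ already controls.

**Lemma 1.** *There exist $0<k_-<k_+$ such that $\mathcal D_k(v)\ge\frac{\nu_E}2\|\nabla_kv\|^2$ for $v\in\mathcal V_k$, whenever $|k|\ge k_+$, or $|k|\le k_-$ and $v=\mathbb Av$.*

**Proof.** The production term is at most $C\|v\|^2\le C|k|^{-2}\|\nabla_kv\|^2$, which settles the first case. In the second case, $v\cdot\nabla U$ involves only the wall-normal component of $v$. Integrating $\nabla_k\cdot v=0$ shows that this component has norm at most $C|k|\|v\|$. The production term is therefore at most $C|k|\|\nabla_kv\|^2$. ∎

Let $\Pi$ be the orthogonal projection that applies $\mathbb A$ and keeps the wavenumbers $|k|\le k_-$. Rotation invariance and nonnegativity give $\mathcal D_k(\mathbb Av)\le\mathcal D_k(v)$. Hence

$$\|\nabla\Pi u\|^2\le C\mathcal D(u). \tag{6}$$

A *test field* is a smooth real divergence-free field on $\mathbb R^d\times\Sigma$ that vanishes near the wall and is $O((1+|x|)^{-d-1})$ together with its derivatives. Given test fields $\phi_i$, we define for $x\in\Gamma$

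$$a_i(x)=\langle u,\phi_i(\cdot-x)\rangle,\quad \ell_i^\nu(x)=\langle u,\mathcal L^{\nu*}\phi_i(\cdot-x)\rangle,\quad n_i(x)=\langle u\cdot\nabla\phi_i(\cdot-x),u\rangle, \tag{7}$$

where $\mathcal L^{\nu*}\phi=\nu\Delta\phi+U\partial_1\phi-(\phi\cdot e_1)\nabla U$. Along a solution of (3), for every $x$, the coefficient $a_i$ is absolutely continuous in time and

$$\dot a_i=\ell_i^\nu+n_i. \tag{8}$$

Set $X(x)=[\nabla u]_x$. For fixed $\epsilon$ and $\nu\le\nu_E$, the Cauchy–Schwarz inequality gives

$$|a_i|+|\ell_i^\nu|\le C[u]_x\le CX,\qquad |\ell_i^\nu-\ell_i^{\nu_E}|\le C(\nu_E-\nu)X,\qquad |n_i|\le CX^2. \tag{9}$$

The next lemma provides the truncated model. We write $a=(a_1,\dots,a_N)^\top$, and similarly $\ell^\nu$ and $n$.

**Lemma 2.** *Assume that there is no neutral mode. Then there exist test fields $\phi_1,\dots,\phi_N$ and a real symmetric matrix $P$ such that, for every c$\Gamma$ and every $u\in\mathcal V$,*

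$$\int_\Gamma a^\top P\ell^{\nu_E}\,dx\le-\|u\|^2+C\mathcal D(u). \tag{10}$$

**Proof.** Fix $k_*\in\mathbb R^d$ and let $\mathcal N=\{v\in\mathcal V_{k_*}:\mathcal D_{k_*}(v)=0\}$. This is a subspace because $\mathcal D_{k_*}\ge0$. It has finite dimension by Rellich's theorem. Its elements solve, with $k=k_*$, the Stokes system

$$\nu_E\Delta_kv-\tfrac12\big((v\cdot\nabla U)e_1+v_1\nabla U\big)=\nabla_kq, \tag{11}$$

so they are smooth up to the wall. Let $L$ be the restriction of $\mathbb P_{k_*}\mathcal L_{k_*}$ to $\mathcal N$. Put $Z=\mathcal N+L\mathcal N$, and let $\iota:\mathcal N\to Z$ be the inclusion.

*Step 1: an LMI.* We claim that some Hermitian operator $H$ on $Z$ satisfies

$$L^*H\iota+\iota^*HL\prec0. \tag{12}$$

Otherwise, the subspace formed by the left-hand sides can be separated from the open cone of negative definite operators. This gives a nonzero $W\succeq0$ on $\mathcal N$ with $LW\iota^*+\iota WL^*=0$. Since $\iota^*$ is onto, the range of $W$ is invariant under $L$, so it contains an eigenvector $v$ of $L$. As $\operatorname{Re}\langle Lv,v\rangle=-\mathcal D_{k_*}(v)=0$, this eigenvector is a neutral mode, a contradiction. After scaling $H$, we have $\operatorname{Re}\langle HLv,v\rangle\le-2\|v\|^2$ on $\mathcal N$.

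*Step 2: coordinates on $Z$.* The functionals $\langle\cdot,\operatorname{curl}_{k_*}\psi\rangle$, with $\psi\in C_c^\infty(\Sigma;\mathbb C^3)$, separate the points of $Z$. Indeed, suppose that they all vanish at $v\in Z$, so that $\operatorname{curl}_{k_*}v=0$.

- If $k_*\ne0$, then $i|k_*|^2v=\nabla_{k_*}(k_*\cdot v)$. Since $v\in\mathcal H_{k_*}$, we get $v=0$.
- If $k_*=0$, then $v$ is a constant vector parallel to the wall, so $v=\mathbb Av$. But $\mathbb A\mathcal N=\{0\}$ by Lemma 1, and $\mathbb A$ commutes with $L$. Hence $\mathbb AZ=\{0\}$ and $v=0$.

Choose finitely many $\psi_i$ whose functionals form coordinates on $Z$, and let $P_*$ be the matrix of the form $\langle H\cdot,\cdot\rangle$ in these coordinates. Define

$$\mathsf a_k(v)=\big(\langle v,\operatorname{curl}_k\psi_i\rangle\big)_i,\qquad \mathsf l_k(v)=\big(\langle v,\mathcal L_k^*\operatorname{curl}_k\psi_i\rangle\big)_i,$$

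where $\mathcal L_k^*$ is the formal adjoint. For $v\in\mathcal N$ we have $\mathsf l_{k_*}(v)=\mathsf a_{k_*}(Lv)$. Hence $\operatorname{Re}\mathsf a_{k_*}(v)^*P_*\mathsf l_{k_*}(v)\le-2\|v\|^2$ on $\mathcal N$. If $\mathcal N=\{0\}$, no $\psi_i$ is needed.

*Step 3: the residual modes.* There is $C$ such that, for $k$ near $k_*$ and all $v\in\mathcal V_k$,

$$\operatorname{Re}\mathsf a_k(v)^*P_*\mathsf l_k(v)\le-\|v\|^2+C\mathcal D_k(v). \tag{13}$$

If not, there are $k^{(j)}\to k_*$ and $v^{(j)}\in\mathcal V_{k^{(j)}}$ of norm one that violate (13) with $C=j$. The left-hand side is bounded, so $\mathcal D_{k^{(j)}}(v^{(j)})\to0$. A subsequence converges weakly in $H_0^1$ and strongly in $L^2$ to some $v\in\mathcal N$ of norm one. The limit of the left-hand side is then at least $-1$, which contradicts Step 2.

*Step 4: gluing.* Cover the ball $|k|\le k_+$ by finitely many such neighbourhoods. Choose smooth real cutoffs $\chi_\alpha$, compactly supported in them, with $\sum\chi_\alpha^2\le1$ and equality on the ball. Consider the complex fields whose Fourier transforms are $\chi_\alpha(k)\operatorname{curl}_k\psi_{\alpha,i}$. They are divergence-free, Schwartz in $x$, and vanish near the wall.

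Multiply (13) by $\chi_\alpha^2$, sum over $\alpha$, and apply Parseval's identity on $\Gamma$. For $|k|\ge k_+$, use $\|v\|^2\le C\mathcal D_k(v)$ from Lemma 1. Taking the real and imaginary parts of the fields as the $\phi_i$ gives (10). ∎

One more coefficient is needed to handle the nonlinearity. It measures the local distortion of the mean flow, which is driven by the Reynolds stress.

**Lemma 3.** *There exist $\epsilon\in(0,1]$, a test field $\phi_0$, and for each $u\in\mathcal V$ a residual $\mathcal R:\Gamma\to[0,\infty)$, depending continuously on $u$, such that for all $\nu\le\nu_E$*

$$\int_\Gamma\mathcal R^2dx\le C\mathcal D(u),\qquad |a_0|+|\ell_0^\nu|\le C\mathcal R,\qquad n_0\le-\frac{\nu_E}2X^2+C\mathcal R^2. \tag{14}$$

**Proof.** Constants are independent of $\epsilon$ until its value is fixed in Step 3.

*Step 1: a divergence-free localization.* We construct a splitting $u=u^c+u^r$ and fields $w_1,\dots,w_d\in H_0^1$, all linear in $u$, such that

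$$\|\nabla u^r\|^2\le C\mathcal D(u),\qquad [\nabla w_j]_x\le C\big(X+[\nabla u^r]_x\big),$$

and such that $v=\rho_xu^c+\sum_j(\partial_j\rho_x)w_j$ belongs to $\mathcal V$.

In the channel, take an even $m\in C_c^\infty(\mathbb R^2\setminus\{0\};[0,1])$ that equals $1$ for $k_-\le|k|\le k_+$. Set $\hat u^c=m\hat u$ and $\hat A=m|k|^{-2}\,ik\times\hat u$, so that $u^c=\operatorname{curl}A$. With $w_j=e_j\times A$ we get $v=\operatorname{curl}(\rho_xA)$. The bounds follow from Lemma 1 and (2).

In the pipe, take $u^r=\Pi u$. Incompressibility gives $\int_\Sigma u^c\cdot e_1\,dy=0$. The divergence on the disc has a bounded linear right inverse $\mathcal B$ from the mean-zero functions of $L^2(\Sigma)$ to $H_0^1(\Sigma)^2$ [6, Section III.3]. Set $w_1=-\mathcal B(u^c\cdot e_1)$, a field orthogonal to $e_1$. Then $\operatorname{div}v=0$, and the bounds follow from (6) and the boundedness of $\mathcal B$.

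*Step 2: local production.* Let $\mathcal D(\cdot,\cdot)$ be the symmetric bilinear form of $\mathcal D$. Since $\mathcal D\ge0$, we have $|\mathcal D(u,v')|\le C\mathcal D(u)^{1/2}\|\nabla v'\|$ for all $v'\in\mathcal V$. So there is $g\in\mathcal V$ with $\mathcal D(u,v')=\langle\nabla g,\nabla v'\rangle$ and $\|\nabla g\|^2\le C\mathcal D(u)$. Define

$$\mathcal R(x)=[\nabla g]_x+[\nabla u^r]_x+[\nabla\Pi u]_x.$$

The first inequality of (14) follows from (2) and (6).

By (1) and Step 1,

$$|v-\rho_xu|+|\nabla v-\rho_x\nabla u|\le\rho_xf\qquad\text{with}\qquad[f]_x\le C(\epsilon X+\mathcal R).$$

Consequently, $\mathcal D(u,v)$ differs from $\nu_EX^2+\int\rho_x(u\cdot\nabla U)u_1$ by at most $CX(\epsilon X+\mathcal R)$. On the other hand, $|\mathcal D(u,v)|=|\langle\nabla g,\nabla v\rangle|\le C\mathcal R(X+\mathcal R)$. Therefore

$$\int_\Omega\rho_x(u\cdot\nabla U)u_1\le-\nu_EX^2+C(\epsilon X^2+\mathcal RX+\mathcal R^2). \tag{15}$$

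*Step 3: the mean-flow field.* Let $\chi\in C_c^\infty(\Sigma;[0,1])$, radial in the pipe, equal $1$ at distance at least $\gamma$ from the wall, with $|\nabla\chi|\le C/\gamma$. Set $\tilde U=\chi(U-c)$, where the constant $c$ is chosen so that $\int_\Sigma\tilde U=0$.

The gradient of $\tilde U-U$ is $O(1/\gamma)$ and is supported in the wall layer of width $\gamma$. On this layer, $\int|u|^2dy\le C\gamma^2\int_\Sigma|\nabla_yu|^2dy$. Replacing $U$ by $\tilde U$ thus changes the left-hand side of (15) by at most $C\gamma X^2$. Fix $\gamma$ so that this is at most $\nu_EX^2/4$.

Since $\tilde U$ has mean zero, there is a smooth compactly supported field $Y(y)$ on $\Sigma$, radial in the pipe, with $\operatorname{div}_yY=\tilde U$. Then

$$\phi_0=\rho\,\tilde Ue_1-(\partial_1\rho)Y$$

is a test field, and by (1)

$$\Big|n_0-\int_\Omega\rho_x(u\cdot\nabla\tilde U)u_1\Big|\le C\epsilon X^2.$$

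Fix $\epsilon\le\min\{1,k_-\}$ small enough. Then (15) and Young's inequality give the third inequality of (14).

Finally, $\phi_0$ and $\mathcal L^{\nu*}\phi_0$ are invariant under $\Pi$ and bounded by $C\rho$. Hence $|a_0|+|\ell_0^\nu|\le C[\Pi u]_x\le C\mathcal R$. ∎

### 3.3 Main result

**Theorem 1.** *Assume that there is no neutral mode. Then there exist $\delta_0,\eta,M>0$ such that, for every $\nu\in[\nu_E-\delta_0,\nu_E]$ and every cell $\Gamma$, every solution of (3) satisfies*

$$\|u(t)\|\le Me^{-\eta t}\|u(0)\|\qquad\text{for all }t\ge0. \tag{16}$$

**Remark 1.** For $\nu>\nu_E$, exponential decay follows directly from (4). Theorem 1 also covers periodic flows with prescribed flux. Indeed, all our test fields have zero flux, so a spatially uniform pressure gradient does not appear in (8).

**Proof.** Let $\nu=\nu_E-\delta$ with $0\le\delta\le\nu_E/2$. Let $T\ge1$ and $\lambda\in(0,1]$ be parameters, on which the constants $C$ below do not depend. Set $I=[1,T+1]$ and $T'=T+2$, and define

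$$e(x)=\int_IX^2\,dt,\qquad S(x)^2=\int_0^{T'}\mathcal R^2\,dt,\qquad Q=\{x\in\Gamma:e(x)<\lambda^2/T\}.$$

*Step 1: outside $Q$, the residual dominates.* Let $\vartheta(t)$ be the piecewise affine function that equals $1$ on $I$ and vanishes at $0$ and $T'$. Multiplying (8), for $i=0$, by $\vartheta$ gives

$$\int_0^{T'}\vartheta n_0\,dt=-\int_0^{T'}(\dot\vartheta a_0+\vartheta\ell_0^\nu)\,dt.$$

By (14), it follows that $e\le C(S^2+\sqrt T\,S)$ at every $x$. Outside $Q$, Young's inequality gives

$$C\sqrt T\,S\le\frac e2+\frac{C^2TS^2}{2e}\le\frac e2+\frac{C^2T^2S^2}{2\lambda^2}.$$

Integrating in $x$, we obtain

$$\int_{\Gamma\setminus Q}e\,dx\le CT^2\lambda^{-2}\int_0^{T'}\mathcal D(u)\,dt. \tag{17}$$

*Step 2: on $Q$, the cubic terms are small.* For $x\in Q$, both $\int_IX\,dt$ and $\int_IX^2dt$ are at most $\lambda$. By (8) and (9),

$$\sup_I|a|\le\frac1T\int_I|a|\,dt+\int_I|\dot a|\,dt\le C\lambda.$$

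Consider the functional

$$V(t)=\frac12\int_Qa^\top Pa\,dx,$$

which satisfies $|V(t)|\le C\|u(t)\|^2$. By (8),

$$\dot V=\int_\Gamma a^\top P\ell^{\nu_E}dx-\int_{\Gamma\setminus Q}a^\top P\ell^{\nu_E}dx+\int_Qa^\top P(\ell^\nu-\ell^{\nu_E}+n)\,dx.$$

We integrate over $I$ and use (9), (10) and the bound on $\sup_I|a|$:

$$V(T+1)-V(1)\le\int_I\big(-\|u\|^2+C\mathcal D(u)\big)dt+C\int_{\Gamma\setminus Q}e\,dx+C(\delta+\lambda)\int_I\|\nabla u\|^2dt.$$

In view of (5), we can fix $\lambda$ and restrict $\delta$, independently of $T$, so that the last term is at most $\frac12\int_I(\|u\|^2+\mathcal D(u))\,dt$. Put $E(t)=\|u(t)\|^2$. Together with (17), this gives constants $C_1\ge1$ and $C_2$ such that

$$\int_IE\,dt\le C_1\sup_{[0,T']}E+C_2T^2\int_0^{T'}\mathcal D(u)\,dt. \tag{18}$$

*Step 3: contraction.* For small $\delta$, (4) and (5) give, for regular $s$ and all $t\ge s$,

$$E(t)+\int_s^t\mathcal D(u)\le E(s)+C_3\delta\int_s^tE.$$

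Let $\Lambda=e^{C_3\delta T'}$. Grönwall's lemma yields

$$\sup_{[0,T']}E\le\Lambda E(0),\qquad \int_0^{T'}\mathcal D(u)\le\Lambda E(0)-E(T'),\qquad \int_IE\ge\frac T\Lambda E(T').$$

Choose $T=2C_1$ and set $K=C_2T^2$. Then (18) becomes

$$E(T')\le\frac{\Lambda(C_1+K)}{2C_1/\Lambda+K}\,E(0).$$

The fraction is less than $1$ when $\Lambda=1$. So there are $\delta_0>0$ and $\mu<1$ such that it is at most $\mu$ for all $\delta\le\delta_0$.

The same argument gives $E(s+T')\le\mu E(s)$ for every regular $s$. Pick $s\in(0,1)$ such that all the times $s+jT'$, $j\in\mathbb N$, are regular. Iterating, and using Grönwall's bound between these times, we obtain (16). ∎

The hypothesis of Theorem 1 can be checked without any computation of eigenvalues.

**Corollary 1.** *The conclusion of Theorem 1 holds if $U$ is real-analytic on $\overline\Sigma$ and its normal derivative is nonzero on at least one wall.*

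The absence of neutral modes for such profiles is proved in the Appendix.

### 3.4 Application to the classical flows

Corollary 1 applies to plane Couette flow $U=y$, to plane Poiseuille flow $U=y(1-y)$, to all their nonzero linear combinations, and to pipe flow $U=1-|y|^2$. For each of these flows there is a number $\mathrm{Re}_*>\mathrm{Re}_E$ such that, for $\mathrm{Re}\le\mathrm{Re}_*$, every perturbation of finite energy decays exponentially in every cell. In particular, no nontrivial steady state, travelling wave or time-periodic solution exists in this range, whether it is spatially periodic with any period or localized.

## 4. Rotating convection

### 4.1 Perturbation system

We now work in the channel, with $e_3$ the vertical direction and $u=(u_h,u_3)$. Write $R=\mathrm{Ra}$, $\sigma=\mathrm{Pr}$ and $\tau=\mathrm{Ta}^{1/2}$, all positive. Perturbations of the conduction state satisfy

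$$\begin{aligned}
&\sigma^{-1}(u_t+u\cdot\nabla u)+\tau e_3\times u+\nabla p=\Delta u+R\theta e_3,\qquad \operatorname{div}u=0,\\
&\theta_t+u\cdot\nabla\theta=\Delta\theta+u_3,\qquad u|_{\partial\Omega}=0,\quad\theta|_{\partial\Omega}=0.
\end{aligned}\tag{19}$$

Set $D_u=\|\nabla u\|$, $D_\theta=\|\nabla\theta\|$ and $\mathcal E=\frac1{2\sigma}\|u\|^2+\frac R2\|\theta\|^2$. The energy inequality is the integrated form of

$$\dot{\mathcal E}\le-D_u^2-RD_\theta^2+2R\langle u_3,\theta\rangle. \tag{20}$$

We recall the maximum principle. The functions $(\theta-y)_+$ and $(y-1-\theta)_+$ are subsolutions of $\partial_t+u\cdot\nabla-\Delta$ that vanish on the walls. When they are tested with their truncated powers, the transport term drops out. Their $L^2$ norms therefore decay exponentially, and so do their $L^\infty$ norms, by Nash's smoothing estimate [16]. Hence every solution has a regular time $t_0$ such that

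$$\|\theta(t)\|_{L^\infty}\le1.1\qquad\text{for }t\ge t_0. \tag{21}$$

One can take $t_0=0$ if the initial temperature $1-y+\theta(0)$ lies in $[0,1]$.

### 4.2 Preliminary spectral reduction

Fix $\kappa>0$ and $h\in(0,1/2]$. The low horizontal modes are selected by the filter $J=e^{\kappa^{-2}\Delta_x}$. Its Gaussian symbol and kernel give

$$\|\nabla_xJf\|\le\frac\kappa2\|f\|,\qquad \|\nabla_xJf\|_{L^\infty}\le\frac\kappa{\sqrt\pi}\|f\|_{L^\infty},\qquad |\langle f,(1-J)g\rangle|\le\frac{\|\nabla f\|\|\nabla g\|}{\kappa^2}. \tag{22}$$

Let $\mathcal If$ be the antiderivative of $f$ in $y$ with zero vertical mean. Its kernel equals $y'$ for $y'<y$ and $y'-1$ for $y'>y$. On $(0,1)$ we have

$$\|\mathcal If\|_{L^2}\le\frac1\pi\|f\|_{L^2},\qquad \|\mathcal If\|_{L^\infty}\le\min\Big\{\frac{\|f\|_{L^2}}{\sqrt3},\frac{\|f\|_{L^\infty}}2\Big\}. \tag{23}$$

Define

$$\Xi=J\mathcal I\theta,\qquad \chi(y)=\min\{1,y/h,(1-y)/h\},\qquad \Psi=\chi\,(\partial_2\Xi,-\partial_1\Xi,0)\in\mathcal V.$$

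Since $\langle u,\nabla\Xi\rangle=0$ and $\partial_y\Xi=J\theta$, we have

$$\langle e_3\times u,\Psi\rangle=-\langle u_h,\chi\nabla_x\Xi\rangle=\langle u_3,J\theta\rangle+\langle u_h,(1-\chi)\nabla_x\Xi\rangle.$$

The production term of (20) is thus a Coriolis term plus a residual:

$$\langle u_3,\theta\rangle=\langle e_3\times u,\Psi\rangle+\mathcal R,\qquad \mathcal R=\langle u_3,(1-J)\theta\rangle-\langle u_h,(1-\chi)\nabla_x\Xi\rangle. \tag{24}$$

Near the lower wall, $|u_h|\le\sqrt y\,\|\partial_yu\|_{L^2(0,h)}$ and $\int_0^h(1-\chi)\sqrt y\,dy=\frac4{15}h^{3/2}$. The same holds at the upper wall. Using (22), (23) and $\frac{4\sqrt2}{15\sqrt3}<\frac14$, we get

$$|\mathcal R|\le\Big(\frac1{\kappa^2}+\frac{h^{3/2}}4\Big)D_uD_\theta. \tag{25}$$

For use in the stability condition, we set

$$\alpha=\frac{R(\kappa+3)}{3\sigma\tau},\qquad \beta=\frac1{\kappa^2}+\frac{h^{3/2}}4+\frac1\tau\Big(\frac\kappa6+\frac1{\sqrt h}\Big)+\frac1{\sigma\tau}\Big(\frac\kappa6+1\Big).$$

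### 4.3 Main result

**Theorem 2.** *Assume that there exist $\kappa>0$ and $h\in(0,1/2]$ such that*

$$\Theta=\begin{bmatrix}\alpha-1&\beta\sqrt R\\ \beta\sqrt R&-1\end{bmatrix}\prec0,$$

*that is, $\alpha+R\beta^2<1$. Then there exist $\eta,M>0$ such that, in every cell, every solution of (19) satisfies*

$$\mathcal E(t)\le Me^{-2\eta(t-t_0)}\mathcal E(t_0)\qquad\text{for }t\ge t_0,$$

*with $t_0$ as in (21).*

**Proof.** Define

$$G=\langle u,\Psi\rangle,\qquad V=\mathcal E+\frac{2R}{\sigma\tau}G.$$

By (22) and (23), $|G|\le\frac\kappa6\|u\|\|\theta\|$. Since $\mathcal E\ge\sqrt{R/\sigma}\,\|u\|\|\theta\|$ and $2/\sqrt\sigma\le1+1/\sigma$, we obtain $|V-\mathcal E|\le\beta\sqrt R\,\mathcal E$. As $\beta\sqrt R<1$, the functional $V$ is equivalent to $\mathcal E$.

For $t\ge t_0$, the temperature equation gives

$$\Xi_t=J\Big[\mathcal I\Delta_x\theta+\partial_y\theta+\mathcal Iu_3-\mathcal I\operatorname{div}_x(u_h\theta)-u_3\theta+\int_0^1u_3\theta\,dy\Big].$$

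This is legitimate for weak solutions, because the kernel of $\mathcal I$ vanishes at $y'=0$ and $y'=1$. Locally in time, we have $\Psi\in L^\infty(\mathcal V)$, $\Psi_t\in L^2(L^2)$ and $u_t\in L^{4/3}(\mathcal V')$. So $G$ is absolutely continuous. With $\zeta=\partial_1u_2-\partial_2u_1$,

$$\dot G=-\sigma\tau\langle e_3\times u,\Psi\rangle-\sigma\langle\nabla u,\nabla\Psi\rangle-\langle u\cdot\nabla u,\Psi\rangle+\langle\zeta,\chi\Xi_t\rangle.$$

By (24), the Coriolis term cancels the production in (20) up to the residual. Hence

$$\dot V\le-D_u^2-RD_\theta^2+2R\mathcal R+\frac{2R}\tau D_u\|\nabla\Psi\|+\frac{2R}{\sigma\tau}\Big(|\langle u\cdot\nabla u,\Psi\rangle|+\|\zeta\|\|\Xi_t\|\Big).$$

We have $\|\zeta\|\le D_u$, $\|u\|\le D_u/\pi$ and $\|\nabla\mathcal I\theta\|\le D_\theta/\pi$. Together with (21)–(23) and $\int_0^1\chi'^2=2/h$, these give

$$\begin{aligned}
\|\nabla\Psi\|&\le\Big(\frac\kappa{2\pi}+\sqrt{\frac2{3h}}\Big)D_\theta\le\Big(\frac\kappa6+\frac1{\sqrt h}\Big)D_\theta,\\
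|\langle u\cdot\nabla u,\Psi\rangle|&\le\|u\|\,D_u\,\|\Psi\|_{L^\infty}\le\frac{1.1\,\kappa}{2\pi^{3/2}}D_u^2,\\
\|\Xi_t\|&\le\Big(\frac\kappa6+1\Big)D_\theta+\Big(\frac1{\pi^2}+\frac{1.1\,\kappa}{2\pi^2}+\frac{1.1}\pi\Big)D_u.
\end{aligned}$$

The coefficients of $D_u^2$ coming from the last two lines add up to at most $0.155\kappa+0.452\le(\kappa+3)/6$. With (25), we conclude that

$$\dot V\le\begin{bmatrix}D_u\\ \sqrt R\,D_\theta\end{bmatrix}^\top\Theta\begin{bmatrix}D_u\\ \sqrt R\,D_\theta\end{bmatrix}\le-cV$$

for some $c>0$ independent of $\Gamma$, by Poincaré's inequality.

This inequality holds in integrated form from every regular $s\ge t_0$. It implies $V(t)\le V(s)$ for $t\ge s$, and then $(1+c)V(s+1)\le V(s)$. Iterating along regular times proves the theorem. ∎

**Corollary 2.** *The conduction state is globally exponentially stable in every cell, in the sense of Theorem 2, if*

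$$\mathrm{Ra}\le\min\Big\{\Big(\frac{\mathrm{Ta}}9\Big)^{2/3},\ \Big(\frac{\mathrm{Pr}^2\,\mathrm{Ta}}4\Big)^{2/5}\Big\}. \tag{26}$$

**Proof.** For $R<6^4=1296$, the energy method applies [11]. Otherwise, take $\kappa=2R^{1/4}$ and $h=(4R)^{-1/3}$. Then

$$\kappa+3\le\tfrac52R^{1/4},\qquad h^{-1/2}\le0.7R^{1/4},\qquad \tfrac\kappa6+1\le\tfrac12R^{1/4}.$$

Condition (26) means that $R^{3/4}\le\tau/3$ and $R^{5/4}\le\sigma\tau/2$. Hence $\alpha\le5/12$ and

$$\beta\sqrt R\le\frac14+\frac18+\frac{1.04}3+\frac1{144}<0.73.$$

Therefore $\alpha+R\beta^2<0.95$, and Theorem 2 applies. ∎

### 4.4 Numerical illustration

For $\mathrm{Pr}=7$, a value typical of water, (26) exceeds the energy threshold as soon as $\mathrm{Ta}\ge10^7$. It gives the following values.

| $\mathrm{Ta}$ | $10^{8}$ | $10^{12}$ | $10^{16}$ |
|---|---|---|---|
| Energy method | $1708$ | $1708$ | $1708$ |
| Corollary 2 | $4.3\times10^3$ | $1.7\times10^5$ | $6.8\times10^6$ |

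When $\mathrm{Pr}\ge\mathrm{Ta}^{1/3}/3$, the minimum in (26) is attained by the first term and exceeds $0.23\,\mathrm{Ta}^{2/3}$. The linear threshold is asymptotic to about $8.7\,\mathrm{Ta}^{2/3}$ [2], so the exponent is optimal in this range.

## 5. Conclusion

We have shown that the energy threshold is not the limit of global stability for the classical shear flows in channels and pipes, and that rotation raises the global stability threshold of convection without bound. The results hold for three-dimensional perturbations of any size, with thresholds that do not depend on the periods.

Two quantitative questions remain open. We have not evaluated the gain $\delta_0$ of Theorem 1, and the value provided by the proof is presumably very small. For convection at fixed Prandtl number, we do not know whether the exponent $2/5$ can be raised to the linear exponent $2/3$.

## Appendix. Proof of Corollary 1

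Suppose that $v$ is a neutral mode, with $\mathbb P_k\mathcal L_kv=isv$. Then $\mathcal D_k(v)=0$, so $v$ solves (11).

*The case $k_1=0$.* The field $v_\perp=v-v_1e_1$ belongs to $\mathcal V_k$. Testing the eigenvalue equation with $v_\perp$ and taking the real part gives $\nabla_kv_\perp=0$, so $v_\perp=0$. Then $0=\mathcal D_k(v)=\nu_E\|\nabla_kv_1\|^2$. Hence $v=0$, a contradiction.

*The case $k_1\ne0$.* In the pipe, each azimuthal Fourier component of $v$ solves the same equations, so we may assume that $v$ has a single azimuthal number $m$. Let $\xi\in[0,1)$ be the distance to a wall on which the normal derivative of $U$ is nonzero. Let $v_1,v_2,v_3$ be the streamwise, spanwise (or azimuthal) and inward normal components of $v$. Set $(l,c)=(k_2,0)$ in the channel and $(l,c)=(m,1)/(1-\xi)$ in the pipe. Primes denote derivatives in $\xi$.

After eliminating the derivatives of $v_3$ by incompressibility, (11) becomes a linear first-order system for $(v_1,v_1',v_2,v_2',v_3,q)$ with analytic coefficients on $[0,1)$. Hence $v$ is analytic in $\xi$ up to the wall.

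Subtract (11) from the eigenvalue equation and set $F=k_1U+s$. For some pressure $\varpi$, we obtain

$$\begin{aligned}
iFv_1+\tfrac12U'v_3+ik_1\varpi&=0, &&\text{(A.1)}\\
iFv_2+il\varpi&=0, &&\text{(A.2)}\\
iFv_3-\tfrac12U'v_1+\varpi'&=0, &&\text{(A.3)}\\
ik_1v_1+ilv_2+v_3'-cv_3&=0. &&\text{(A.4)}
\end{aligned}$$

By (A.1), $\varpi$ is analytic and $\varpi(0)=0$. If $v_1$ and $v_2$ vanished identically, so would $v_3$, by (A.4). Hence

$$(v_1,v_2)=(b_1,b_2)\,\xi^j+O(\xi^{j+1})$$

for some $j\ge1$ and $(b_1,b_2)\neq0$. Write $l_0=l(0)$ and $U_0'=U'(0)\ne0$. Equations (A.4) and (A.3) give

$$v_3=-\frac{i(k_1b_1+l_0b_2)}{j+1}\,\xi^{j+1}+O(\xi^{j+2}),\qquad \varpi=\frac{U_0'b_1}{2(j+1)}\,\xi^{j+1}+O(\xi^{j+2}).$$

If $F(0)\ne0$, the terms of order $\xi^j$ in (A.1) and (A.2) give $b_1=b_2=0$.

If $F(0)=0$, then $F=k_1U_0'\xi+O(\xi^2)$, and the terms of order $\xi^{j+1}$ give

$$k_1b_1-\frac{l_0}{2(j+1)}\,b_2=0,\qquad \frac{l_0}{2(j+1)}\,b_1+k_1b_2=0.$$

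The determinant of this system is at least $k_1^2>0$, so again $b_1=b_2=0$.

Both alternatives contradict the choice of $(b_1,b_2)$. There is therefore no neutral mode, and Theorem 1 applies. ∎
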